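\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{Pairwise Optimal Transport with Quadratic Cost:\\ A Dimension-Free Coupling for Log-Concave Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pairwise coupling assigns to each distribution $P$ a random vector $X_P\sim P$, all on one probability space, so that every pair is transported at nearly optimal cost. Li and Anantharam showed that for the quadratic cost on $\R^n$, $n\ge2$, no finite approximation ratio is possible over all distributions. We show that this obstruction disappears when one member of the pair is log-concave, and that the ratio is then independent of the dimension. A single coupling of all distributions with finite second moment satisfies $\E|X_P-X_Q|^2\le200\,W_2^2(P,Q)$ for every log-concave $P$ and every $Q$. In particular, the log-concave distributions under the 2-Wasserstein distance embed into Hilbert space with distortion less than $15$, in every dimension. More generally, if $\Lambda$ is the total failure of log-concavity of $P$ along the heat flow, the ratio is at most $200e^{8\Lambda}$, and every coupling incurs a ratio exponential in $\Lambda$ on some pair. The coupling drives the stochastic localization processes of all distributions by one Brownian motion.
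\end{abstract}

\section{Introduction}

Optimal transport couples two distributions at a time. Li and Anantharam \cite{LA} asked how well a whole collection can be coupled at once. They sought random variables $X_P\sim P$ such that every $\E[c(X_P,X_Q)]$ is within a factor $r$ of the optimal transport cost between $P$ and $Q$. For $c(x,y)=|x-y|^q$ on $\R^n$ with $0<q<1$, they found that the best $r$ has order $n^{q/2}$. For $q=1$ the problem is tied to embedding the earth mover's distance into $L_1$, where the optimal distortion on grids is now known \cite{GO,GORY}.

The quadratic cost, which is the one most used in analysis and statistics, lies outside this theory. For $n\ge2$ the ratio is infinite, already for distributions with two atoms \cite{LA}. Li and Anantharam single out convex costs as a shortcoming of their setting, and propose truncating the cost. Any untruncated result has to restrict the distributions, since the Wasserstein space over $\R^3$ does not even embed coarsely into Hilbert space \cite{ANN}. The question is whether a large and natural class of distributions can be coupled with a bounded ratio.

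We show that the log-concave distributions form such a class. The ratio is an absolute constant, and only one distribution in each pair needs to be log-concave. We assume no smoothness, no strong convexity, no bound on the support and no bound on the condition number. We also determine the exponential order at which the ratio deteriorates away from log-concavity.

Two earlier cases are classical. Quantile functions give ratio $1$ on the line. For Gaussians, the coupling by matrix square roots gives ratio $2$, by the Araki--Yamagami inequality \cite{AY}. The usual general candidate takes $X_P$ to be the Brenier map from a fixed reference measure to $P$. Its dependence on $P$ is H\"older on bounded sets \cite{DM}, and it is not Lipschitz in general \cite{Gigli}. Embeddings of large subsets of Wasserstein spaces are also studied in \cite{LM}. We know of no earlier finite bound on the ratio for all log-concave distributions.

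The process we use is Eldan's stochastic localization \cite{Eldan}, which is closely related to F\"ollmer's process \cite{Follmer}; see \cite{EM} for its description by Gaussian channels. It reveals a sample through observations with decreasing noise, as does the sequential Poisson functional representation of \cite{LA}. Driving two such processes by the same Brownian motion is a known device for bounding $W_2$ from above \cite{EMZ,KL}.

The closest work to ours is that of Alberts, Xu and Ye \cite{AXY}. They introduced the distance $(\E|X_P-X_Q|^2)^{1/2}$ induced by this coupling and showed that it is topologically equivalent to $W_2$ on a compact set. The deterministic heat-flow map of Kim and Milman \cite{KM} is known to be stable in relative Fisher information \cite{CPZ}, and in $W_2$ up to a logarithmic factor when one target is regular \cite{CEP}. Our contribution is a Lipschitz bound with no logarithm and no dependence on the dimension or on the distributions.

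Comparing the two processes separately at each noise level $s$ leads to the divergent integral $\int W_2^2(P,Q)\dd s/s$. We remove the divergence in two steps. An exact entropy identity lets us compare the coupling with an optimal one through a single use of convexity. The remaining error is then bounded by the information about the optimal displacement that is \emph{first revealed} near level $s$. That information can be summed over all levels.

Section \ref{sec:main} states the results and Section \ref{sec:app} gives applications. Section \ref{sec:coupling} defines the coupling and proves the identity. Section \ref{sec:multi} proves the multiscale estimate and the main theorem. Lower bounds are in Section \ref{sec:lb}, and open questions in Section \ref{sec:conj}.

\subsection*{Notation}

Logarithms are natural. We write $|x|$ for the Euclidean norm, $\|X\|:=(\E|X|^2)^{1/2}$ for a random vector $X$, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. The distributions on $\R^n$ with finite second moment form $\mathcal P_2(\R^n)$, and $W_2(P,Q):=\min\|X-X'\|$ over $X\sim P$, $X'\sim Q$. Log-concave distributions may be supported on a proper affine subspace.

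For $s>0$, the densities of $P*\mathrm N(0,s\mathrm I)$ and $Q*\mathrm N(0,s\mathrm I)$ are $p_s$ and $q_s$. Whenever $s$ and $t$ appear together, $t=1/s$. Differential entropy is $h$, mutual information is $I$, and $\mmse(V\mid\cdot):=\|V-\E[V\mid\cdot]\|^2$. The letters $G,G_0,G_1,G_2$ denote independent standard Gaussian vectors, independent of everything introduced before them.

\section{Main Results}\label{sec:main}

Throughout, $c(x,y)=|x-y|^2$.

\begin{defn}[\cite{LA}]
The \emph{optimal pairwise coupling ratio} $r_c^*(\mathcal C)$ of a collection $\mathcal C\subseteq\mathcal P_2(\R^n)$ is the infimum of the $r\ge1$ for which there are random vectors $X_P\sim P$, $P\in\mathcal C$, on the standard probability space with $\|X_P-X_Q\|^2\le rW_2^2(P,Q)$ for all $P,Q\in\mathcal C$.
\end{defn}

\subsection{Log-Concave Distributions}

\begin{thm}\label{thm:lc}
For every $n$ there is a coupling $\{X_P\}_{P\in\mathcal P_2(\R^n)}$ on the standard probability space such that
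\[
W_2^2(P,Q)\le\E|X_P-X_Q|^2\le200\,W_2^2(P,Q)
\]
for every log-concave $P$ and every $Q\in\mathcal P_2(\R^n)$.
\end{thm}

We have not optimized the constant. This theorem is the case $\Lambda(P)=0$ of Theorem \ref{thm:main} below.

\subsection{Distributions of Bounded Defect}

\begin{defn}
Let $\lambda_P(s)\in[0,\infty]$ be the least $\lambda\ge0$ such that $\nabla^2\log p_s\preceq\lambda\mathrm I$ on $\R^n$. The \emph{defect} of $P$ is
\[
\Lambda(P):=\int_0^\infty\lambda_P(s)\dd s .
\]
Let $\mathcal C_{n,\Lambda}:=\{P\in\mathcal P_2(\R^n):\Lambda(P)\le\Lambda\}$.
\end{defn}

The defect is invariant under isometries and dilations. Integrals of this type also control Lipschitz constants of heat-flow transport maps \cite{MS,BP}. The following bounds are checked in Appendix \ref{app:defect}.
\begin{enumerate}
\item[(a)] If $P$ is log-concave, then $\Lambda(P)=0$.
\item[(b)] If $P=\nu*\mathrm N(0,\sigma^2\mathrm I)$ with $\nu$ supported in a ball of radius $R$, then $\Lambda(P)\le R^2/\sigma^2$.
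\item[(c)] If $P$ has density $e^{-g_1-g_2}$, where $g_1$ is $\alpha$-strongly convex and $g_2$ is $L$-Lipschitz, then $\Lambda(P)\le L^2/\alpha+4L/\sqrt\alpha$.
\end{enumerate}

\begin{thm}\label{thm:main}
For every $n$, the universal Brownian coupling of Definition \ref{def:ubc} satisfies
\[
\E|X_P-X_Q|^2\le200\,e^{8\Lambda(P)}\,W_2^2(P,Q)
\]
for all $P,Q\in\mathcal P_2(\R^n)$ with $\Lambda(P)<\infty$.
\end{thm}

The proof is in Section \ref{sec:proof}. The next result, proved in Section \ref{sec:lb}, shows that no coupling avoids the exponential.

\begin{prop}\label{prop:lb}
Let $n\ge2$. The log-concave distributions on $\R^n$ have $r_c^*\ge2$. For $\Lambda\ge1$,
\[
r_c^*(\mathcal C_{n,\Lambda})\ge\frac{e^{(\sqrt\Lambda-1)^2/2}}{75\Lambda}.
\]
\end{prop}

Together these results give $\log r_c^*(\mathcal C_{n,\Lambda})=\Theta(1+\Lambda)$, uniformly in $n\ge2$ and $\Lambda\ge0$.

\section{Applications}\label{sec:app}

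\subsection{Embedding into Hilbert Space}

The map $P\mapsto X_P$ takes values in $L_2([0,1];\R^n)$, so Theorem \ref{thm:main} gives the following.

\begin{cor}
The metric space $(\mathcal C_{n,\Lambda},W_2)$ embeds into Hilbert space with distortion less than $15e^{4\Lambda}$. In particular, the log-concave distributions on $\R^n$ embed with distortion less than $15$.
\end{cor}

Euclidean methods for dimension reduction, sketching and nearest neighbor search therefore apply to log-concave distributions, at the price of a constant factor. The embedding does not depend on the data set.

\subsection{Robust and Distributed Transport Plans}

Let $\pi_{P,Q}$ be the law of $(X_P,X_Q)$, and let $P,Q$ be log-concave. This plan has at most $200$ times the optimal cost. For arbitrary perturbations $P',Q'\in\mathcal P_2(\R^n)$,
\[
W_2^2(\pi_{P,Q},\pi_{P',Q'})\le200\big(W_2^2(P,P')+W_2^2(Q,Q')\big).
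\]
A party who knows only $P$ and the shared randomness can produce $X_P$. This gives quadratic-cost versions of the robust and distributed plans in \cite[Section 3]{LA}.

\subsection{Approximating the Wasserstein Distance}

Let $m^P_t(\theta)$ be the mean of the distribution proportional to $e^{\langle\theta,x\rangle-t|x|^2/2}P(\mathrm dx)$. This is the denoiser used in diffusion models. For log-concave $P$ it is the mean of a log-concave distribution, the kind of quantity estimated by sampling algorithms such as \cite{LV}.

\begin{prop}\label{prop:alg}
Let $P,Q$ be log-concave on $\R^n$ with second moments at most $1$, and let $0<\epsilon<1$. Using $\mathrm{poly}(n/\epsilon)$ evaluations of $m^P$ and $m^Q$, each to accuracy $1/\mathrm{poly}(n/\epsilon)$, one can output a number $\hat W$ such that, with probability at least $0.9$,
\[
W_2(P,Q)-\epsilon\le\hat W\le15\,W_2(P,Q)+\epsilon .
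\]
\end{prop}

The proof is in Appendix \ref{app:alg}.

\section{Universal Brownian Coupling}\label{sec:coupling}

\subsection{Gaussian Channels}

We recall four standard facts. Let $X$ and $A$ be square-integrable random vectors, $\mathcal H$ a $\sigma$-algebra, and $\tilde B$ a Brownian motion independent of $(X,A,\mathcal H)$. Put
\[
\theta_t:=tX+\tilde B_t,\qquad\G_t:=\mathcal H\vee\sigma(\theta_r:r\le t),\qquad M_t:=\E[X\mid\G_t].
\]
\begin{enumerate}
\item[(G1)] The law of $(X,A)$ given $\G_t$ depends only on $\mathcal H$ and $\theta_t$. The \emph{innovation} $B_t:=\theta_t-\int_0^tM_r\dd r$ is a $(\G_t)$-Brownian motion, and so is independent of $\mathcal H$ \cite[Chapter 7]{LS}.
\item[(G2)] $\E[A\mid\G_t]=\E[A\mid\mathcal H]+\int_0^t\Cov(A,X\mid\G_r)\dd B_r$. This is the filtering equation \cite[Chapter 8]{LS}. Second moments suffice here: apply It\^o's formula to Bayes' rule for positive times, and use Blumenthal's zero-one law at time $0$.
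\item[(G3)] $I(X;\theta_t\mid\mathcal H)=\frac12\int_0^t\mmse(X\mid\G_r)\dd r$ \cite{GSV}.
\item[(G4)] If $X\sim P$ and $Y=X+\sqrt sG$, then
\[
\nabla\log p_s(Y)=\frac{\E[X\mid Y]-Y}{s},\qquad\nabla^2\log p_s(Y)=\frac{\Cov(X\mid Y)}{s^2}-\frac{\mathrm I}{s},
\]
and de Bruijn's identity holds: $\frac{\mathrm d}{\mathrm ds}h(p_s)=\frac12\|\nabla\log p_s(Y)\|^2\le\frac n{2s}$ (see \cite{GSV}).
\end{enumerate}

\subsection{The Coupling}

For $X\sim P$ and trivial $\mathcal H$, let $\mathsf L_P$ be the joint law of the innovation and the observation process $(B,\theta)$. Note that $X=\lim_{t\to\infty}\theta_t/t$.

\begin{defn}\label{def:ubc}
On the standard probability space, fix a Brownian motion $B$ in $\R^n$ and an independent uniform variable $U$. For each $P\in\mathcal P_2(\R^n)$, choose a measurable function $\theta^P$ of $(B,U)$ such that $(B,\theta^P)\sim\mathsf L_P$. The \emph{universal Brownian coupling} is $X_P:=\lim_{t\to\infty}\theta^P_t/t$.
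\end{defn}

Such a function exists because the path spaces are Polish. The process solves $\mathrm d\theta^P_t=m^P_t(\theta^P_t)\dd t+\mathrm dB_t$. The variable $U$ only spares us from discussing strong solutions for general $P$. We will see that $X_P$ is a function of $B$ alone when $\Lambda(P)<\infty$.

Fix $P$ and $Q$. For the analysis we take $\theta^P$ and $\theta^Q$ to be \emph{conditionally independent given $B$}, and we return to Definition \ref{def:ubc} at the end of Section \ref{sec:proof}. Let $\G^P_t$, $\G^Q_t$ and $\mathcal F_t$ be the natural filtrations of $\theta^P$, $\theta^Q$ and $B$. Let $\G_t:=\G^P_t\vee\G^Q_t$.

\begin{lem}\label{lem:glue}
If $F$ is integrable and $\G^Q_\infty$-measurable, then $\E[F\mid\G_t]=\E[F\mid\G^Q_t]$. The same holds with $P$ in place of $Q$.
\end{lem}

\begin{proof}
Let $F_1$ be bounded and $\G^P_t$-measurable. Then
\[
\E[F_1\mid\G^Q_\infty]=\E[F_1\mid\mathcal F_\infty]=\E[F_1\mid\mathcal F_t].
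\]
The first equality is conditional independence. The second holds because the increments of $B$ after time $t$ are independent of $\G^P_t$. The right side is $\G^Q_t$-measurable. Hence $\E[FF_1F_2]=\E\big[\E[F\mid\G^Q_t]F_1F_2\big]$ for every bounded $\G^Q_t$-measurable $F_2$.
\end{proof}

In particular, $B$, $M^P_t:=\E[X_P\mid\G^P_t]$ and $M^Q_t:=\E[X_Q\mid\G^Q_t]$ are all $(\G_t)$-martingales.

\subsection{An Entropy Identity}

Index by the noise level $s=1/t$, and put
\[
Y_s:=\theta^P_t/t,\qquad Z_s:=\theta^Q_t/t,\qquad D_s:=Z_s-Y_s,
\]
\[
S^P_s:=\nabla\log p_s(Y_s),\qquad S^Q_s:=\nabla\log q_s(Z_s),\qquad N_s:=S^Q_s-S^P_s .
\]
Thus $Y_s$ and $Z_s$ have densities $p_s$ and $q_s$. By (G4),
\[
S^Q_s=tM^Q_t-\theta^Q_t=\int_0^tr\dd M^Q_r-B_t ,
\]
and likewise for $P$. So $S^P$, $S^Q$ and $N$ are martingales in $t$.

Since the two processes share $B$, we have $D_s=t^{-1}\int_0^t(M^Q_r-M^P_r)\dd r$. Let $v:=\E X_Q-\E X_P$. Then $D_s$ is bounded in $L_2$, has mean $v$, and satisfies
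\begin{equation}\label{eq:D}
\frac{\mathrm dD_s}{\mathrm ds}=-N_s,\qquad\lim_{s\to\infty}D_s=v,\qquad\lim_{s\to0}D_s=X_Q-X_P,
\end{equation}
with both limits in $L_2$.

\begin{lem}\label{lem:id}
For every $s>0$,
\[
\E\langle D_s,S^Q_s\rangle=h(p_s)-h(q_s)+\tfrac12\E\langle D_s,N_s\rangle .
\]
\end{lem}

\begin{proof}
For $s'>s$, write $D_s=D_{s'}+\int_s^{s'}N_u\dd u$. The martingale property gives
\[
\E\langle D_s,S^Q_s\rangle=\E\langle D_{s'},S^Q_{s'}\rangle+\int_s^{s'}\E\langle N_u,S^Q_u\rangle\dd u,
\]
and the same formula with $N$ in place of $S^Q$. Since $N=S^Q-S^P$,
\[
\langle N,S^Q\rangle-\tfrac12|N|^2=\tfrac12|S^Q|^2-\tfrac12|S^P|^2 .
\]
By de Bruijn's identity, the quantity
\[
\E\langle D_s,S^Q_s\rangle-\tfrac12\E\langle D_s,N_s\rangle-h(p_s)+h(q_s)
\]
therefore does not depend on $s$. It tends to $0$ as $s\to\infty$. Indeed, both scores have norm at most $\sqrt{n/s}$. By (G3), both entropies equal $\frac n2\log(2\pi es)+O(1/s)$.
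\end{proof}

\section{A Multiscale Estimate}\label{sec:multi}

\subsection{Transporting One Noisy Sample to Another}

The next estimate makes no assumption of log-concavity. It takes a noisy sample of $Q$, subtracts an estimate of the displacement, and measures how well the result fits $p_s$. The last term in \eqref{eq:K} is the first-order correction for the change of volume.

\begin{prop}\label{prop:key}
Let $(X,X')$ be any coupling of $P,Q\in\mathcal P_2(\R^n)$. Put $V:=X'-X$ and $\omega:=\|V-\E V\|$. For $s>0$ let
\[
Z:=X'+\sqrt sG_1,\qquad O:=V+\sqrt sG_2,\qquad A:=\E[V\mid Z,O],
\]
\begin{equation}\label{eq:K}
K(s):=-\E\log p_s(Z-A)-h(q_s)-\E\langle A,\nabla\log q_s(Z)\rangle .
\end{equation}
There is a measurable function $k\ge0$ such that $K\le k$ and $\int_0^\infty k(s)\dd s\le22.5\,\omega^2$.
\end{prop}

All terms in \eqref{eq:K} are finite, since $|\log p_s(y)|$ grows at most quadratically.

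\begin{proof}
\emph{Step 1: absorbing the displacement into the noise.} Fix $s$, and put $\sigma:=s/3$ and $T:=1/\sigma=3t$. Only the joint law of $(X,X',Z,O)$ matters, so we may build the noise in $Z$ from three independent parts. Let $\tilde B$ be a Brownian motion independent of all the other variables, and set
\[
Y^0:=X+\sqrt\sigma G_0,\qquad\xi_r:=rV+\tilde B_r,\qquad Z:=Y^0+\xi_T/T+\sqrt\sigma G .
\]
Then $Z-X'\sim\mathrm N(0,s\mathrm I)$ is independent of $(X,X',O)$, as required. Let
\[
H:=\big(Y^0,(\xi_r)_{r\le T}\big),\qquad V_r:=\E[V\mid Y^0,\xi_r],\qquad\bar V:=\frac1T\int_0^TV_r\dd r .
\]
By (G1), the innovation $\xi_T-T\bar V$ has law $\mathrm N(0,T\mathrm I)$ and is independent of $Y^0$. Hence
\[
Y':=Y^0+\xi_T/T-\bar V
\]
is a function of $H$ with density $p_{2\sigma}$, and
\begin{equation}\label{eq:absorb}
Z=Y'+\bar V+\sqrt\sigma G .
\end{equation}
The displacement $V$ has been replaced by $\bar V$, which contains only what can be seen at this noise level.

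\medskip
\emph{Step 2: a variational bound.} Let $\phi$ be the density of $\mathrm N(0,\sigma\mathrm I)$, so that $p_s(y)=\E\,\phi(y-Y')$. For every $y$ and every distribution $\nu$ on the range of $H$, the Gibbs inequality gives
\[
-\log p_s(y)\le D_{\mathrm{KL}}(\nu\,\|\,\mathrm{Law}(H))-\int\log\phi(y-Y')\dd\nu .
\]
Take $y=Z-A$, let $\nu$ be the law of $H$ given $(Z,O)$, and average. By \eqref{eq:absorb},
\[
-\E\log p_s(Z-A)\le I(H;Z,O)+\frac n2\log(2\pi\sigma)+\frac{\|\sqrt\sigma G+\bar V-A\|^2}{2\sigma}.
\]
The chain rule gives
\[
I(H;Z,O)=h(q_s)-\frac n2\log(2\pi e\sigma)+I(H;O\mid Z).
\]
The vector $G$ is independent of $\bar V$, and $\E[\sqrt\sigma G\mid X,X',O,Z]=(\sigma/s)(Z-X')$. Expanding the square therefore yields
\[
\frac{\|\sqrt\sigma G+\bar V-A\|^2}{2\sigma}=\frac n2+\frac{\|\bar V-A\|^2}{2\sigma}+t\,\E\langle A,X'-Z\rangle .
\]
The terms involving $n$ cancel. Since $\nabla\log q_s(Z)=t(\E[X'\mid Z]-Z)$, we obtain
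\begin{equation}\label{eq:three}
K(s)\le I(H;O\mid Z)+\frac{3t}2\|\bar V-A\|^2+t\,\E\big\langle A,X'-\E[X'\mid Z]\big\rangle .
\end{equation}

\medskip
\emph{Step 3: the first two terms.} Consider observations $a_iX'+b_iV+\mathrm N(0,\sigma_i\mathrm I)$ with independent noises. Their \emph{precision} is the $2\times2$ matrix
\[
J:=\sum_i\sigma_i^{-1}(a_i,b_i)^{\mathsf T}(a_i,b_i).
\]
By sufficiency, the mean square error in estimating $V$ from them depends only on $J$. It is non-increasing in the positive semidefinite order, because increasing $J$ amounts to adding observations. Let $\mu(r)$ be this error when $J=r\mathrm I_2$. Then $\mu$ is non-increasing and $0\le\mu\le\omega^2$. Define
\[
\delta(t):=\int_0^1\big(\mu(ut)-\mu(10t)\big)\dd u .
\]

Let $O_r$ denote a further observation of $V$ with precision $\mathrm{diag}(0,r)$, so that $O_t$ has the same law as $O$. Recall that $X=X'-V$. For $0<u\le1$ we have the following precisions.
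\begin{itemize}
\item $(Z,O_{ut})$ has precision $\mathrm{diag}(t,ut)\succeq ut\,\mathrm I_2$.
\item $(Y^0,\xi_{uT})$ has precision $t\left(\begin{smallmatrix}3&-3\\-3&3+3u\end{smallmatrix}\right)\succeq ut\,\mathrm I_2$. Indeed, the difference has positive trace and determinant $t^2(3u-2u^2)>0$.
\item $(H,O_{ut})$ has precision at most $(6t+3t+t)\mathrm I_2=10t\,\mathrm I_2$.
\end{itemize}

Given $V$, the observation $O$ is independent of $(H,Z)$. Also, $Z$ is a function of $H$ and the independent vector $G$. Hence, by the chain rule and (G3),
\begin{align*}
I(H;O\mid Z)&=I(V;O\mid Z)-I(V;O\mid H)\\
&=\frac12\int_0^t\big(\mmse(V\mid Z,O_r)-\mmse(V\mid H,O_r)\big)\dd r\le\frac t2\,\delta(t).
\end{align*}

Next let $V^*:=\E[V\mid H,O]=\E[V\mid H,O,G]$. Both $A$ and $V_{uT}$ are conditional expectations of $V$ given less information. By orthogonality,
\[
\|V^*-A\|^2\le\mu(t)-\mu(10t)\le\delta(t),\qquad\|V^*-V_{uT}\|^2\le\mu(ut)-\mu(10t).
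\]
Averaging the second bound over $u$ gives $\|V^*-\bar V\|^2\le\delta(t)$. So $\|\bar V-A\|^2\le4\delta(t)$, and the first two terms of \eqref{eq:three} total at most $6.5\,t\,\delta(t)$.

Because $\mu$ is monotone with values in $[0,\omega^2]$,
\[
\int_0^\infty\big(\mu(ut)-\mu(10t)\big)\frac{\mathrm dt}t\le\omega^2\log\frac{10}u .
\]
Using $|\mathrm ds|=\mathrm dt/t^2$, we conclude that
\begin{equation}\label{eq:first}
\int_0^\infty t\,\delta(t)\dd s=\int_0^\infty\delta(t)\frac{\mathrm dt}t\le(1+\log10)\,\omega^2 .
\end{equation}

\medskip
\emph{Step 4: the last term.} Conditioning on observations with precision $\mathrm{diag}(t,r)$, define $\alpha,\beta\ge0$ by
\[
\alpha(t,r)^2:=\E\|\Cov(V,V\mid\cdot)\|_{\HS}^2,\qquad\beta(t,r)^2:=\E\|\Cov(X',V\mid\cdot)\|_{\HS}^2 .
\]
The last term of \eqref{eq:three} equals
\[
t\,\E\big\langle\E[V\mid Z,O]-\E[V\mid Z],\ \E[X'\mid Z,O]-\E[X'\mid Z]\big\rangle .
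\]
Apply (G2) with signal $V$ and side information $Z$, up to time $t$, to both differences. By the It\^o isometry and Cauchy--Schwarz, this term is at most
\[
b(t):=t\int_0^t\alpha(t,r)\beta(t,r)\dd r=t^2\int_0^1(\alpha\beta)(t,ut)\dd u .
\]
Now fix $u$, and apply (G2) to the signal $(X',\sqrt u\,V)\in\R^{2n}$. At time $t$ this gives precision $\mathrm{diag}(t,ut)$. The martingale of conditional expectations of $V$ has total variance at most $\omega^2$, so
\[
\int_0^\infty\big(\beta(t,ut)^2+u\,\alpha(t,ut)^2\big)\dd t\le\omega^2 .
\]
Since $\alpha\beta\le(\beta^2+u\alpha^2)/(2\sqrt u)$,
\begin{equation}\label{eq:second}
\int_0^\infty b(t)\dd s=\int_0^1\!\int_0^\infty(\alpha\beta)(t,ut)\dd t\dd u\le\omega^2\int_0^1\frac{\mathrm du}{2\sqrt u}=\omega^2 .
\end{equation}

Take $k(s):=6.5\,t\,\delta(t)+b(t)$. The result follows from \eqref{eq:first} and \eqref{eq:second}, as $6.5(1+\log10)+1<22.5$.
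\end{proof}

\subsection{Proof of the Upper Bound}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work with the conditionally independent pair of Section \ref{sec:coupling}. Put $X':=X_Q$. Using fresh randomness, draw $X$ given $X'$ so that $(X,X')$ is an optimal coupling of $P$ and $Q$. This $X$ is a new variable, different from $X_P$. With $V:=X'-X$ and $\omega:=\|V-v\|$, we have $\E V=v$ and
\[
W_2^2(P,Q)=|v|^2+\omega^2 .
\]

Fix $s$ with $\lambda_P(s)<\infty$, which holds for almost every $s$. Let $O:=V+\sqrt sG_2$ and $A:=\E[V\mid Z_s,O]$. Then $(X,X',Z_s,O)$ has the law considered in Proposition \ref{prop:key}.

By Lemma \ref{lem:glue} and (G1), the law of $(V,O)$ given $\G_t$ depends only on $Z_s$. Therefore
\[
\E[A\mid\G_t]=\E[A\mid Z_s]=\E[V\mid Z_s]=\E[V\mid\G_t].
\]
Since $N_s$ is $\G_t$-measurable,
\begin{equation}\label{eq:pair}
\E\langle A,N_s\rangle=\E\langle V,N_s\rangle .
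\end{equation}

The Hessian of $-\log p_s$ is at least $-\lambda_P(s)\mathrm I$. Compare this function at the points $Y_s$ and $Z_s-A=Y_s+(D_s-A)$, and take expectations:
\[
-\E\log p_s(Z_s-A)\ge h(p_s)-\E\langle D_s-A,S^P_s\rangle-\frac{\lambda_P(s)}2\|D_s-A\|^2 .
\]
This is the only place where the hypothesis on $P$ enters. Substitute $S^P_s=S^Q_s-N_s$, and use Lemma \ref{lem:id} for $\E\langle D_s,S^Q_s\rangle$. The entropy $h(p_s)$ cancels, and by \eqref{eq:K} and \eqref{eq:pair},
\begin{equation}\label{eq:diff}
\tfrac12\E\langle D_s,N_s\rangle\le\E\langle V,N_s\rangle+k(s)+\frac{\lambda_P(s)}2\|D_s-A\|^2 .
\end{equation}

Let $\rho(s):=\|D_s-v\|$, which is bounded. Since $\|A-v\|\le\omega$, we have $\|D_s-A\|^2\le2\rho(s)^2+2\omega^2$. Integrate \eqref{eq:diff} from $s$ to $\infty$. By \eqref{eq:D}, the left side integrates to
\[
\tfrac14\big(\|D_s\|^2-|v|^2\big)=\tfrac14\rho(s)^2 .
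\]
The first term on the right integrates to
\[
\E\langle V,D_s-v\rangle=\E\langle V-v,D_s-v\rangle\le\omega\rho(s)\le\tfrac18\rho(s)^2+2\omega^2 .
\]
With Proposition \ref{prop:key}, this gives
\[
\rho(s)^2+\omega^2\le197\,\omega^2+8\int_s^\infty\lambda_P(u)\big(\rho(u)^2+\omega^2\big)\dd u .
\]
Gr\"onwall's inequality yields $\rho(s)^2\le197e^{8\Lambda(P)}\omega^2$. Letting $s\to0$,
\begin{equation}\label{eq:final}
\|X_Q-X_P\|^2\le|v|^2+197e^{8\Lambda(P)}\omega^2\le200e^{8\Lambda(P)}W_2^2(P,Q).
\end{equation}

It remains to pass to Definition \ref{def:ubc}. Apply \eqref{eq:final} with $Q=P$. Two copies of $X_P$ that are conditionally independent given $B$ then agree almost surely, so $X_P$ is almost surely a function of $B$. The law of $(X_P,X_Q)$ is therefore determined by $\mathsf L_P$ and $\mathsf L_Q$. In particular, it is the same in Definition \ref{def:ubc} as for the conditionally independent pair.
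\end{proof}

\section{Lower Bounds on $r_c^*$}\label{sec:lb}

Both bounds rotate a symmetric distribution through half a turn. The first reflects the known Euclidean distortion of $\R^2/\{\pm1\}$ \cite{CIM}. The second is a smoothed version of the two-atom obstruction in \cite{LA}.

\begin{proof}[Proof of Proposition \ref{prop:lb}]
Let $e_\varphi:=(\cos\varphi,\sin\varphi,0,\dots,0)$. In each part, suppose that $X_\varphi\sim P_\varphi$ is a coupling with ratio $r$.

First take $P_\varphi:=\mathrm N(0,e_\varphi e_\varphi^{\mathsf T})$. Then $W_2(P_\varphi,P_{\varphi'})\le|\varphi-\varphi'|$, so $\varphi\mapsto X_\varphi$ is a $\pi$-periodic, $\sqrt r$-Lipschitz curve in Hilbert space. Write it as $\sum_jc_je^{2ij\varphi}$. The vectors $X_\varphi$ and $X_{\varphi+\pi/2}$ are orthogonal, so $\|X_\varphi-X_{\varphi+\pi/2}\|^2=2$. By Parseval's identity,
\[
2=4\sum_{j\text{ odd}}\|c_j\|^2\le\sum_j4j^2\|c_j\|^2\le r .
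\]

Next let $R:=\sqrt\Lambda\ge1$ and
\[
P_\varphi:=\tfrac12\mathrm N(Re_\varphi,\mathrm I)+\tfrac12\mathrm N(-Re_\varphi,\mathrm I).
\]
These distributions lie in $\mathcal C_{n,\Lambda}$ by example (b), and $W_2(P_\varphi,P_{\varphi'})\le R|\varphi-\varphi'|$. Put $T_\varphi:=\langle X_\varphi,e_\varphi\rangle$. Since $P_\pi=P_0$, we have $T_\pi=-T_0$. The first two coordinates of $X_\varphi$ have second moment $R^2+2\le3R^2$. Hence
\[
\|T_\varphi-T_{\varphi'}\|\le L|\varphi-\varphi'|,\qquad L:=(1+\sqrt3)\sqrt r\,R .
\]
Also $\mathbf P(|T_\varphi|<1)\le\epsilon:=\frac12e^{-(R-1)^2/2}$.

Let $\psi(x):=\max\{-1,\min\{1,x\}\}$. If $|x|,|y|\ge1$, then $|\psi(x)-\psi(y)|\le|x-y|^2/2$. On the remaining event we use $|\psi(x)-\psi(y)|\le|x-y|$ and Cauchy--Schwarz. This gives
\[
\E|\psi(T_\varphi)-\psi(T_{\varphi'})|\le\sqrt{2\epsilon}\,L|\varphi-\varphi'|+\tfrac12L^2|\varphi-\varphi'|^2 .
\]
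Sum over a partition of $[0,\pi]$ and let its mesh tend to $0$. We get
\[
1\le2(1-\epsilon)\le2\,\E|\psi(T_0)|\le\pi L\sqrt{2\epsilon}.
\]
The claim follows because $\pi^2(1+\sqrt3)^2<75$.
\end{proof}

\section{Conjectures}\label{sec:conj}

We leave the following questions open.
\begin{enumerate}
\item \emph{Is $r_c^*=2$ for the log-concave distributions on $\R^n$, $n\ge2$?} We have shown that it lies in $[2,200]$.
\item \emph{Does Theorem \ref{thm:lc} hold for the cost $|x-y|^q$ with $q\ge1$, $q\ne2$?} Our proof uses orthogonality in $L_2$ at several points.
\item \emph{Do the Brenier maps from a standard Gaussian achieve a dimension-free ratio on log-concave distributions?} Our coupling is a function of a Brownian path, and the argument does not apply to these maps.
\end{enumerate}

\appendix

\section{Bounds on the Defect}\label{app:defect}

For (a), convolution preserves log-concavity \cite{Prekopa}.

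For (b), apply (G4) to $\nu$ with noise variance $\sigma^2+s$. The conditional covariance is at most $R^2\mathrm I$, so $\lambda_P(s)\le R^2/(\sigma^2+s)^2$. This integrates to $R^2/\sigma^2$.

For (c), we use the following bound from \cite{BP}. If $g_1$ is $\gamma$-strongly convex and $g_2$ is $L$-Lipschitz, then the density $e^{-g_1-g_2}$ has covariance at most $(\gamma^{-1/2}+L/\gamma)^2\mathrm I$. The conditional law of $X$ given $X+\sqrt sG$ has this form with $\gamma=\alpha+t$. By (G4),
\[
\lambda_P(s)\le t^2\big(2L(\alpha+t)^{-3/2}+L^2(\alpha+t)^{-2}\big).
\]
Integrating against $\mathrm dt/t^2$ gives (c).

\section{Proof of Proposition \ref{prop:alg}}\label{app:alg}

By Borell's moment comparison \cite{Borell}, the fourth moments of $P$ and $Q$ are at most an absolute constant $C$. Let $\hat m$ approximate $m^P$ to accuracy $\sqrt\tau$. Simulate $\ell$ steps of size $\tau$:
\[
\hat\theta_0:=0,\qquad\hat\theta_{j+1}:=\hat\theta_j+\tau\,\hat m_{j\tau}(\hat\theta_j)+B_{(j+1)\tau}-B_{j\tau}.
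\]
By (a) and (G4), $m^P_t$ is $(1/t)$-Lipschitz. By (G2), $\|M^P_r-M^P_{r'}\|^2\le C|r-r'|$. With $C':=1+\sqrt C$, the errors $d_j:=\|\hat\theta_j-\theta^P_{j\tau}\|$ therefore satisfy
\[
d_1\le C'\tau^{3/2},\qquad d_{j+1}\le(1+1/j)\,d_j+C'\tau^{3/2}.
\]
Divide by $j+1$ and sum. The estimate $\hat X_P:=\hat\theta_\ell/(\ell\tau)$ obeys
\[
\|\hat X_P-X_P\|\le C'\sqrt\tau\,(1+\log\ell)+\sqrt{n/(\ell\tau)} .
\]
For $\tau=\sqrt{n/\ell}$ and a suitable $\ell=\mathrm{poly}(n/\epsilon)$, this is at most $\epsilon/100$. Compute $\hat X_Q$ in the same way, from the same $B$.

Let $\hat W$ be the root mean square of $|\hat X_P-\hat X_Q|$ over $J$ independent runs. By the triangle and Markov inequalities, with probability at least $0.95$ it is within $\epsilon/2$ of the root mean square of $|X_P-X_Q|$ over the same runs. The variance of $|X_P-X_Q|^2$ is at most $16C$. For $J=O(\epsilon^{-4})$, Chebyshev's inequality puts the latter root mean square within $\epsilon/2$ of $\|X_P-X_Q\|$, with probability at least $0.95$. Theorem \ref{thm:lc} completes the proof. \qed

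\end{document}
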